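# The spectral gap of the open exclusion process from double-row operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the spectral gap of the totally asymmetric simple exclusion process on a segment of any length $L\ge2$, for all entry and exit rates in $(0,1]$. The gap is an explicit function of the unique solution of one real equation. From this we prove the dynamical phase diagram predicted by de Gier and Essler, including the transition inside the low and high density phases, the $L^{-2}$ law on the coexistence line, and the $L^{-3/2}$ law with its constant in the maximal current phase. We extend the last result to the partially asymmetric process with four general boundary rates.

**Contents.** 1. Introduction. 2. Vertex weights and the Markov generator. 3. Row operators and functional relations. 4. Exact formula for the gap. 5. Asymptotics. 6. Partial asymmetry. Appendix A. A Poisson formula.

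## 1. Introduction

### 1.1. Background

The asymmetric simple exclusion process (ASEP) with two open boundaries is a standard model of transport between reservoirs. Its stationary state was found in [DEHP93] and is now understood in fine detail; see [SY26] for recent results. Much less has been proved about the rate at which that state is approached.

De Gier and Essler [dGE05, dGE06] used the Bethe ansatz to predict the spectral gap of the totally asymmetric process (TASEP). Their phase diagram contains a transition line that is invisible in the stationary state, and which was later tested numerically in [PBE11]. Partial asymmetry was studied in [dGE08]. Godreau and Prolhac [GP20, GP21] derived exact expressions in the maximal current phase and its crossovers. These works do not prove that the Bethe solution they select is the slowest mode.

Rigorous work has concentrated on mixing times. These are of order $L$ in the low and high density phases [GNS23]. For the TASEP they are of order $L^2$ on the coexistence line [ES24] and $L^{3/2}$ in the maximal current phase [Sch23, SS22]. Such estimates determine neither the limit of the gap nor the constants in its decay. To our knowledge the predictions have remained unproved, and the purpose of this paper is to prove them.

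### 1.2. Exclusion process with two boundaries

Particles occupy the sites $1,\dots,L$, with $L\ge2$ and at most one particle per site. They jump right at rate $1$ and left at rate $q\in[0,1)$. They enter and leave site $1$ at rates $\alpha>0$ and $\gamma\ge0$, and they leave and enter site $L$ at rates $\beta>0$ and $\delta\ge0$. We write
$$\alpha=\frac{1-q}{(1+a)(1+c)},\quad \gamma=-ac\,\alpha,\quad \beta=\frac{1-q}{(1+b)(1+d)},\quad \delta=-bd\,\beta,$$
with $a,b\ge0$ and $-1<c,d\le0$. The *spectral gap* of the generator $M$ is
$$\Delta_L=\min\{-\operatorname{Re}E: E\text{ a nonzero eigenvalue of }M\}.$$
By *TASEP* we mean the case $q=c=d=0$, so that $\alpha,\beta\in(0,1]$. In that case we put
$$p=2\alpha-1,\qquad r=2\beta-1.$$

### 1.3. Double-row operators

Our starting point is the study of the six-vertex model in half-space by Garbali, de Gier, Mead and Wheeler [GdGMW23]. Their double-row operator is trivial at $x=0,\pm1$, and its values at $x$ and $1/x$ are mutually inverse. They combine such specializations with a degree bound to fix a partition function by interpolation.

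We apply this scheme to an eigenvalue. On a segment the inversion identity survives to order $2L+2$ at $x=1$, and for the TASEP interpolation then leaves one unknown constant $\kappa$. Inversion identities were used to describe open spin chains in [CYSW13]. The equations we reach are forms of those in [LM11, CN18] for $q=0$ and in [LP14] for $q>0$.

The new step is to prove which solution gives the gap. A coupling shows that $-\Delta_L$ is a Perron–Frobenius eigenvalue, so its solution moves continuously with the rates. We identify that solution for small rates and show that its roots can never exchange roles.

### 1.4. An exact formula

For $\kappa>0$, the equation
$$(1-s^2)^L(p^2-s^2)(r^2-s^2)=\kappa s^2$$
has $L+2$ pairs of roots $\pm s_j$ with $\operatorname{Re}s_j\ge0$. Lemma 4.1 singles out a real root $s_0$ and two further roots $s_{\pm1}$. Put $\sigma_j=s_j$ for $j=\pm1$, and also for $j=0$ if $pr<0$. Put $\sigma_j=-s_j$ in all other cases.

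**Theorem 1.1** (Theorem 4.3 below). For the TASEP there is exactly one $\kappa>0$ such that $\prod_j(1-\sigma_j)=2^L(1+p)(1+r)$. At this value,
$$\Delta_L=\frac14\Big(L+p+r+\sum_j\sigma_j\Big).$$

### 1.5. Low and high density phases

Particle–hole symmetry exchanges $\alpha$ and $\beta$, so we may assume $\alpha\le\beta$.

**Theorem 1.2** (Theorem 5.1 below). Consider the TASEP with $\alpha\le\beta$ and $\alpha<1/2$. Put $\hat b=\max(b,a^{-1/3})$ and $z_*=(a\hat b)^{1/2}$. Then
$$\lim_{L\to\infty}\Delta_L=\Delta_\infty:=\frac1{1+a}+\frac1{1+\hat b}-\frac2{1+z_*}.\tag{1.1}$$
If $b\ne a^{-1/3}$, then
$$\Delta_L=\Delta_\infty+\frac{k^2\pi^2+o(1)}{(z_*-z_*^{-1})L^2},\qquad k=\begin{cases}1,&b>a^{-1/3},\\2,&b<a^{-1/3}.\end{cases}\tag{1.2}$$

The curve $b=a^{-1/3}$ is the transition of de Gier and Essler. On the coexistence line $\alpha=\beta<1/2$ one has $\Delta_\infty=0$.

### 1.6. Maximal current phase

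For $\tau>0$, let $W$ be the solution of $We^W=1/\tau$ with $\pi<\operatorname{Im}W<2\pi$, and put
$$J_k=\frac1{4\pi}\int_{\mathbb R}v^k\log\big(1+\tau v^2e^{-v^2}\big)\,\mathrm dv.$$
Exactly one $\tau$ satisfies $2\operatorname{Re}W^{1/2}=J_0$. At that value define $g=-\frac13\operatorname{Re}W^{3/2}-\frac12J_2$.

**Theorem 1.3** (Theorems 5.2 and 6.2 below). Let $a,b<1$, and consider either the TASEP or the ASEP with $0<q<1$. Then $g>0$ and
$$\lim_{L\to\infty}L^{3/2}\Delta_L=(1-q)\,g.$$

Numerically $g\approx3.578$, in agreement with [dGE06, GP20]. For the TASEP, Theorem 5.2 also treats the edges of this phase and the crossover window around $\alpha=\beta=1/2$.

### 1.7. Future prospects

The following questions are not settled here.

- For $q>0$ we treat only $a,b<1$. In the other phases the function $\mathcal Q$ of Section 6 has poles in the closed unit disc, and a further analysis is needed.
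- On the curve $b=a^{-1/3}$ we obtain (1.1), but not the next term.
- The higher eigenvalues described in [GP20]. They have no Perron–Frobenius interpretation that we know of.

## 2. Vertex weights and the Markov generator

This section fixes the local weights and establishes the one probabilistic fact we need. Let $V=\mathbb C^2$ have basis $|0\rangle,|1\rangle$. Matrices act on column vectors.

### 2.1. Bulk weights

Define $m\in\operatorname{End}(V\otimes V)$ by
$$m|10\rangle=|01\rangle-|10\rangle,\qquad m|01\rangle=q\big(|10\rangle-|01\rangle\big),\qquad m|00\rangle=m|11\rangle=0.$$
The stochastic six-vertex weights form the matrix
$$\check R(u)=1+\frac{1-u}{1-qu}\,m.$$
A subscript $i$ indicates action on factors $i,i+1$. We have $\check R(u)\check R(1/u)=1$ and the Yang–Baxter equation
$$\check R_i(u)\check R_{i+1}(uv)\check R_i(v)=\check R_{i+1}(v)\check R_i(uv)\check R_{i+1}(u).$$

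### 2.2. Boundary weights

Put
$$n_-=\begin{pmatrix}-1&-ac\\1&ac\end{pmatrix},\qquad n_+=\begin{pmatrix}bd&1\\-bd&-1\end{pmatrix},$$
$$K_-(x)=1+\frac{(1-x^2)\,n_-}{(1+ax)(1+cx)},\qquad K_+(x)=1+\frac{(1-x^2)\,n_+}{(1+bx)(1+dx)}.$$
Up to reparametrization, these are the boundary weights of [GdGMW23] and their mirror image. They satisfy $K_\pm(x)K_\pm(1/x)=1$. The dual boundary matrix is
$$\widetilde K(x)=\frac{1-qx^2}{(1+bx)(1+dx)}\begin{pmatrix}1+\omega&1\\-bd/q&(\omega-bd)/q\end{pmatrix},\qquad \omega=\frac{(qx+b)(qx+d)}{1-q^2x^2}.$$
For the TASEP we set $d=0$ and let $q\to0$, which gives $(1+bx)\widetilde K=\left(\begin{smallmatrix}1&1\\0&bx\end{smallmatrix}\right)$.

**Lemma 2.1.** $\operatorname{Tr}_2\big(\widetilde K_2(x)\check R(x^2)\big)=K_+(x)$.

*Proof.* With $N=(1+bx)(1+dx)$, direct computation gives $\operatorname{Tr}\widetilde K=1+(1-x^2)\omega/N$ and $\operatorname{Tr}_2(\widetilde K_2m)=(1-qx^2)(n_+-\omega)/N$. Insert these in the definition of $\check R$. ∎

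### 2.3. The slowest mode

The generator on $V^{\otimes L}$ is $M=\alpha\,n_-+\sum_{i=1}^{L-1}m_i+\beta\,n_+$, where $n_-$ acts on site $1$ and $n_+$ on site $L$. The next argument is of a standard type for monotone chains [KK77].

**Lemma 2.2.** The number $-\Delta_L$ is negative and is an algebraically simple eigenvalue of $M$.

*Proof.* Consider words $\eta$ of length $L$ in $\{0,*,1\}$ with exactly one $*$. Let $\eta^+$ and $\eta^-$ be obtained by replacing $*$ with $1$ and $0$. Run these two configurations with common clocks, and kill the pair when they agree.

The resulting sub-Markov generator $\mathcal N$ exchanges adjacent letters at rate $1$ or $q$ according to the order $1>*>0$. At the end sites it acts on $0,1$ as $M$ does, and it kills $*$ at rate $\alpha+\gamma$ or $\beta+\delta$. The map $\partial\eta=\eta^+-\eta^-$ satisfies $M\partial=\partial\mathcal N$. Its image is the space of vectors with coordinate sum zero, which carries the whole spectrum of $M$ except for one eigenvalue $0$.

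The matrix $\mathcal N$ is irreducible. From any word, particles fed in from the left push $*$ to site $1$, and emptying the other sites gives $*0\cdots0$. Conversely, from $*0\cdots0$ one can place a particle to the right of $*$ by moving $*$ to site $2$, injecting a particle and letting it overtake. Place in this way, from right to left, all particles wanted to the right of $*$. Then move $*$ to its site and inject the rest.

By the Perron–Frobenius theorem, the eigenvalue of $\mathcal N$ with largest real part is simple and negative, and has a positive eigenvector $\phi$. Pairing with the number of particles shows that $\partial\phi\neq0$. So this eigenvalue survives in the quotient, where it is again simple and dominant. ∎

## 3. Row operators and functional relations

Here we derive the equation satisfied by the double-row eigenvalue on the slowest mode.

### 3.1. Double-row operators

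**Definition 3.1.** For parameters $y_1,\dots,y_L$, define on $V^{\otimes(L+1)}$
$$U_L(x)=\check R_L(xy_L)\cdots\check R_1(xy_1)\,K_-(x)\,\check R_1(x/y_1)\cdots\check R_L(x/y_L),$$
where $K_-$ acts on the first factor. The *double-row operator* on $V^{\otimes L}$ is
$$T(x)=\operatorname{Tr}_{L+1}\big(\widetilde K_{L+1}(x)\,U_L(x)\big).$$
Unless stated otherwise, all $y_j=1$. We write $U^{ij}$ for the block $\langle i|U_L|j\rangle$ in the last factor.

We quote two classical properties of $T$. Throughout, $\prod_e$ runs over $e=a,b,c,d$.

**Proposition 3.2** ([Skl88]; see [CRV14] for the stochastic normalization). For $0<q<1$, the operators $T(x)$ commute with one another. They obey the crossing relation $T(x)=\rho(-x)\,T(1/(qx))$, where
$$\rho(z)=q^{L-1}\Big(\frac{1+z}{1+qz}\Big)^{2L}\frac{1-z^2}{1-q^2z^2}\prod_e\frac{e-qz}{1-ez}.$$

Commutativity extends to the TASEP by continuity. The crossing relation is used only in Section 6.

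### 3.2. Special values

**Proposition 3.3.** For generic boundary parameters, the following hold.

1. $T(\pm1)=1$ and $T'(1)=-2M/(1-q)$.
2. $T(0)=1+abcd\,q^{L-1}$.
3. $T(x)T(1/x)-1$ vanishes to order at least $2L+2$ at $x=1$, and at least $2$ at $x=-1$.

*Proof.* **(1)** Unitarity gives $U_L(\pm1)=1$ for any $y_j$, and Lemma 2.1 gives $\operatorname{Tr}\widetilde K(\pm1)=1$. Next,
$$U_L'(1)=-\frac2{1-q}\Big(\alpha n_-+\sum_{i=1}^Lm_i\Big).$$
Differentiating Lemma 2.1 at $x=1$ shows that the term $m_L$ and the derivative of $\widetilde K$ together contribute $K_+'(1)=-2\beta n_+/(1-q)$.

**(2)** We have $\check R(0)|10\rangle=|01\rangle$ and $\check R(0)|01\rangle=q|10\rangle+(1-q)|01\rangle$. Induction on $L$, starting from $U_0=K_-(0)$, gives $U^{00}=0$, $U^{10}=1$ and $U^{01}=-ac\,q^L$. The lower right entry of $\widetilde K(0)$ is zero, and the formula follows.

**(3)** Take generic $y_j$. Since $\check R(1)=1$, Lemma 2.1 gives
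$$T(y_L)=K_+(y_L)\,U_{L-1}(y_L),\qquad T(1/y_L)=U_{L-1}(1/y_L)\,K_+(1/y_L).$$
These are mutually inverse by unitarity. By the Yang–Baxter equation, exchanging $y_i$ and $y_{i+1}$ conjugates $T(x)$ by $\check R_i(y_{i+1}/y_i)$. Hence $T(x)T(1/x)-1$ vanishes at all the points $y_j^{\pm1}$. It has double zeros at $\pm1$ because $T(\pm1)=1$. Now let all $y_j\to1$. ∎

By part (1), $T(x)$ commutes with $M$. It therefore preserves the eigenline of Lemma 2.2. We write $\Lambda(z)$ for the eigenvalue of $T(-z)$ on this line. It is real on the real axis and depends continuously on the rates. We also use the variable
$$s=\frac{1-z}{1+z}=\frac{1+x}{1-x},\qquad x=-z.$$
The points $x=-1,0,1$ correspond to $s=0,1,\infty$. By Proposition 3.3(1),
$$\Lambda=1-\frac{4\Delta_L}{(1-q)s}+O(s^{-2}),\qquad s\to\infty.\tag{3.1}$$

### 3.3. Interpolation in the totally asymmetric case

Let $Q_0(s)=(s+1)^L(s+p)(s+r)$.

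**Theorem 3.4.** For the TASEP, $Q=Q_0\Lambda$ is a real monic polynomial in $s$ of degree $L+2$. Its coefficients are continuous and bounded for $(\alpha,\beta)\in(0,1]^2$. For some real $\kappa$,
$$Q(s)Q(-s)=(1-s^2)^L(p^2-s^2)(r^2-s^2)-\kappa s^2.\tag{3.2}$$
Moreover, if $\sigma_j$ are the roots of $Q$, then
$$Q(0)=pr,\qquad Q(1)=Q_0(1),\qquad 4\Delta_L=L+p+r+\sum_j\sigma_j.\tag{3.3}$$

*Proof.* Here $U^{01}=0$. Let $A,B,D$ be $U^{00},U^{10},U^{11}$ multiplied by $1+ax$. For $L=0$ they equal $x(a+x)$, $1-x^2$ and $1+ax$. With $e_{ij}$ the matrix units, adding a site replaces them by
$$\begin{aligned}A'&=A\otimes e_{00}+xB\otimes e_{10}+x^2D\otimes e_{11},\\ B'&=(1-x)\big(B\otimes1+(A+xD)\otimes e_{01}\big),\\ D'&=A\otimes e_{00}+B\otimes e_{10}+D\otimes e_{11}.\end{aligned}$$
Thus $\deg A,\deg B\le L+2$ and $\deg D\le L+1$. It follows that
$$\mathbf t(x):=(1+ax)(1+bx)T(x)=A+B+bxD$$
has degree at most $L+2$. The entries of $\alpha\beta\,\mathbf t(x)$ are polynomials in $\alpha,\beta$.

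The Laurent polynomial
$$\mathbf t(x)\mathbf t(1/x)-(1+ax)(1+a/x)(1+bx)(1+b/x)$$
has exponents between $-L-2$ and $L+2$. Proposition 3.3(3) supplies $2L+4$ zeros. So it equals $(2-x-1/x)^L(1-x^2)(1-x^{-2})$ times an operator independent of $x$. By continuity this holds for all $a,b$.

Since $1+ax=(s+p)/(\alpha(s+1))$, the function $Q$ is the eigenvalue of $\alpha\beta(s+1)^{L+2}\mathbf t(x)$. The substitution $x\mapsto1/x$ is $s\mapsto-s$, and the identity above becomes (3.2). Finally, (3.3) expresses $T(-1)=1$, $T(0)=1$ and (3.1). ∎

## 4. Exact formula for the gap

Equation (3.2) leaves a choice of sign for each root of $Q$. In this section, which concerns the TASEP, we determine these signs and then $\kappa$.

### 4.1. Distinguished roots

The numbers $\sigma_j^2$ are the roots of
$$(1-\xi)^L(p^2-\xi)(r^2-\xi)=\kappa\xi.\tag{4.1}$$
With principal arguments, define
$$G(\xi)=\frac{(1-\xi)^L(p^2-\xi)(r^2-\xi)}{\xi},$$
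$$\Theta(\xi)=L|\arg(1-\xi)|+|\arg\xi|-|\arg(\xi-p^2)|-|\arg(\xi-r^2)|.$$
The function $\Theta$ is jointly continuous in $\xi,p,r$ for $\xi\notin\{0,1,p^2,r^2\}$. It agrees with $\pm\arg G$ modulo $2\pi$.

**Lemma 4.1.** Let $\kappa>0$ and $p,r\in(-1,1]$.

1. Equation (4.1) has exactly one root $\xi_0$ in $(-\infty,\min(p^2,r^2)]$. It is simple, nonnegative and nonincreasing in $\kappa$.
2. At the other roots $\Theta\in2\pi\mathbb Z$. Exactly two of them, $\xi_{\pm1}$, have $\Theta=0$.
3. There is $\kappa_0\ge0$ such that $\xi_{\pm1}\in(\max(p^2,r^2),1)$ for $\kappa\le\kappa_0$, while $\xi_{\pm1}$ are nonreal conjugates for $\kappa>\kappa_0$.

*Proof.* There are no negative roots. On $[0,\min(p^2,r^2)]$, the left side of (4.1) minus the right side has negative derivative and passes through zero. This gives (1).

The other roots avoid $0,1,p^2,r^2$ and satisfy $G=\kappa>0$. So $\Theta$ is constant along each continuous branch of them, and we may count as $\kappa\to\infty$. Then $(-\xi)^{L+1}\sim-\kappa$ and $\Theta=(L+1)|\arg(-\xi)|-\pi+o(1)$, which gives (2).

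To the right of $\min(p^2,r^2)$, the real zeros of $\Theta$ form the interval in (3). Take $\kappa_0$ to be the maximum of $G$ there, or $0$ if the interval is empty. ∎

We write $s_j=\sqrt{\xi_j}$, with $\operatorname{Re}s_j\ge0$. When $\xi_{\pm1}$ are nonreal we take $\operatorname{Im}s_1>0$. Put $\chi=1$ if $pr<0$, and $\chi=0$ otherwise.

### 4.2. Selection of the slowest mode

**Proposition 4.2.** In Theorem 3.4 one has $\kappa>0$. The roots of $Q$ with positive real part are $s_1$, $s_{-1}$ and, if $\chi=1$, also $s_0$.

*Proof.* **(i) $\kappa$ never vanishes.** Suppose $\kappa=0$. Since $Q(1)\ne0$, equation (3.2) forces $Q=(s+1)^L(s+\epsilon p)(s+\epsilon'r)$ for some signs $\epsilon,\epsilon'$. The first two relations in (3.3) give $\epsilon p+\epsilon'r=p+r$. The third then gives $\Delta_L=0$, which contradicts Lemma 2.2.

**(ii) Small rates.** Fix $L$ and let $\alpha=\beta=\varepsilon\to0$. At $\varepsilon=0$ the chain has the $L+1$ absorbing states $0^{L-k}1^k$, and its other eigenvalues are at most $-1$. To first order in $\varepsilon$, the index $k$ performs a simple random walk on $\{0,\dots,L\}$ with rates $\varepsilon$. Degenerate perturbation theory gives
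$$\Delta_L=2\varepsilon(1-\cos\varphi)+o(\varepsilon),\qquad\varphi=\frac\pi{L+1}.\tag{4.2}$$

By (3.2), $\kappa=-Q(1)Q(-1)=O(\varepsilon^2)$. Hence every $\sigma_j^2\to1$. By (3.3), exactly two roots of $Q$ tend to $+1$; call them $\sigma$ and $\sigma'$.

Write $\sigma_j^2=1-4\varepsilon\omega_j$, and let $\omega,\omega'$ correspond to $\sigma,\sigma'$. The $\omega_j$ are the roots of
$$X^L(X-1+\varepsilon)^2=\kappa'(1-4\varepsilon X),\qquad\kappa'=\kappa/(4\varepsilon)^{L+2}.$$
In particular their sum is $2-2\varepsilon$. The condition $Q(1)=2^{L+2}\varepsilon^2$ gives $\omega\omega'\to1$, so the smaller of $|\omega|,|\omega'|$ is bounded. Since $1-4\varepsilon\omega_j\to1$, it follows that $\kappa'$ is bounded, and then that all the $\omega_j$ are bounded.

Inserting $\sigma_j=\pm(1-2\varepsilon\omega_j)+O(\varepsilon^2)$ in (3.3) yields
$$\Delta_L=\varepsilon(2-\omega-\omega')+O(\varepsilon^2).$$
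By (4.2), the pair $\omega,\omega'$ tends to $e^{\pm i\varphi}$. Therefore $\kappa'\to2-2\cos\varphi>0$, and
$$\Theta(\sigma^2)\to L\varphi-2\big(\tfrac\pi2-\tfrac\varphi2\big)=0.$$
For small $\varepsilon$ we conclude that $\kappa>0$ and $\{\sigma,\sigma'\}=\{s_1,s_{-1}\}$.

**(iii) Continuation.** By (i), (ii) and continuity, $\kappa>0$ on the whole square $(0,1]^2$. Follow the roots of $Q$ along a path in this square, and set aside the root $\sigma_0=\pm s_0$. By Lemma 4.1, each remaining root stays off the imaginary axis and keeps its value of $\Theta$. So those with positive real part are always $s_{\pm1}$.

The product of the numbers $-\sigma_j$ over these remaining roots is positive. Hence $Q(0)=pr$ shows that $\sigma_0>0$ exactly when $pr<0$. ∎

### 4.3. Reduction to one real equation

Put $f(s)=\frac12\log\left|\frac{1+s}{1-s}\right|$, $p_-=\max(-p,0)$ and $r_-=\max(-r,0)$. For $\kappa>0$ define
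$$w(v)=\log\Big(1+\frac{\kappa v^2}{(1+v^2)^L(p^2+v^2)(r^2+v^2)}\Big),$$
$$I_0=\frac1{4\pi}\int_{\mathbb R}\frac{w(v)\,\mathrm dv}{1+v^2},\qquad I_1=\frac1{4\pi}\int_{\mathbb R}w(v)\,\mathrm dv,$$
$$\Phi(\kappa)=f(s_1)+f(s_{-1})+\chi f(s_0)-f(p_-)-f(r_-)-I_0.$$

**Theorem 4.3.** The function $\Phi$ has exactly one zero. This zero exceeds $\kappa_0$, and $\Phi$ is positive before it and negative after it. At the zero,
$$2\Delta_L=s_1+s_{-1}+\chi s_0-p_--r_--I_1.\tag{4.3}$$

*Proof.* **(i) Existence.** For any $\kappa>0$, form $Q$ from the roots prescribed in Section 1.4. Lemma A.1, applied to $Q/Q_0$, gives $\log\big(Q(1)/Q_0(1)\big)=-2\Phi(\kappa)$. By Proposition 4.2, the polynomial of Theorem 3.4 is of this form. So its $\kappa$ is a zero of $\Phi$, and (4.3) follows from (3.1) and Lemma A.1.

**(ii) $\Phi>0$ on $(0,\kappa_0]$.** Here $s_{\pm1}$ are real and exceed $\mu=\max(|p|,|r|)$. Drop the factors $(1+v^2)^{-L}$ and $(1+v^2)^{-1}$ in $I_0$, and use $\int_{\mathbb R}\log\frac{v^2+t^2}{v^2+t'^2}\,\mathrm dv=2\pi(t-t')$ for $t,t'\ge0$. This gives
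$$2I_0\le\sqrt{(|p|+|r|)^2+\kappa}-|p|-|r|.$$
Since $(1-\xi_1)^L\le1$, we also have
$$\kappa\le\frac{(\xi_1-p^2)(\xi_1-r^2)}{\xi_1}=\Big(s_1+\frac{|pr|}{s_1}\Big)^2-(|p|+|r|)^2.$$
Hence $2I_0\le s_1-\mu$. On the other hand, $\Phi+I_0\ge f(s_1)-f(\mu)\ge s_1-\mu>0$. So $\Phi>0$.

**(iii) $\Phi$ decreases strictly on $(\kappa_0,\infty)$.** The integral $I_0$ increases strictly, and $s_0$ does not increase. It remains to show that $f(s_1)$ decreases.

Put $u=(1+s)/(1-s)=\varrho e^{i\varphi}$, so that $f(s)=\frac12\log\varrho$. At $s=s_1$ we have $\varrho>1$ and $0<\varphi<\pi$. For real $t$ let $\psi_t=\arg(u-t)$, and let $\psi_\infty=\pi$. Factorizing in $u$ gives
$$\Theta(s^2)=(2L+2)\psi_{-1}-L\varphi+2\psi_1-\sum_t(\psi_t+\psi_{1/t}).$$
The sum runs over the two values $t=\frac{1+|p|}{1-|p|}$ and $t=\frac{1+|r|}{1-|r|}$, both in $[1,\infty]$.

Let $D_t=\psi_t-\varphi\,\partial_\varphi\psi_t$. For $t\ge0$ the derivative $\partial_t\psi_t=\varrho\sin\varphi/|u-t|^2$, divided by $\varphi$, decreases in $\varphi$. Therefore $D_t$ increases with $t\ge0$, starting from $D_0=0$.

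Also, $\psi_{-1}$ vanishes at $\varphi=0$. It is strictly convex, because $\partial_\varphi\psi_{-1}=\frac12+\frac{\varrho^2-1}{2|u+1|^2}$. So $D_{-1}<0$, and
$$\Theta-\varphi\,\partial_\varphi\Theta=(2L+2)D_{-1}+2D_1-\sum_t(D_t+D_{1/t})<0.$$
At $s_1$ we have $\Theta=0$, and thus $\partial_\varphi\Theta>0$.

Near this point $\arg G=-\Theta$, so $\mathrm d\log G/\mathrm d\log u$ has negative real part. The same is true of its reciprocal, which along the root is $\mathrm d\log u/\mathrm d\log\kappa$. Hence $\varrho$ decreases with $\kappa$. ∎

Together with Theorem 3.4, this proves Theorem 1.1.

**Remark 4.4.** For $L=2$ and $\alpha=\beta=1/2$ one finds $\kappa=16$ and $Q=s(s^3-s+4)$, so $\Delta_2=1/2$. This agrees with direct diagonalization of the $4\times4$ generator.

## 5. Asymptotics

We now let $L\to\infty$ in Theorem 4.3. The letter $C$ denotes positive constants independent of $L$.

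### 5.1. Low and high density phases

**Theorem 5.1.** For the TASEP with $\alpha\le\beta$ and $\alpha<1/2$, the expansions (1.1) and (1.2) hold.

*Proof.* Here $p<0$ and $p\le r$. Let $\kappa$ be the zero of $\Phi$, and write $\xi=\xi_1$, which is nonreal. The bound $w(v)\le\kappa/(p^2(1+v^2))$ gives $I_0\le I_1\le C\kappa$. The condition $\Theta=0$ reads
$$L|\arg(1-\xi)|+|\arg\xi|=|\arg(\xi-p^2)|+|\arg(\xi-r^2)|.\tag{5.1}$$
In particular $|\arg(1-\xi)|\le2\pi/L$. Along a subsequence, $\xi\to\xi_*\in[-\infty,1]$.

**(i) The limit lies in $(0,1)$.** If $\xi_*=1$, then $f(s_1)\to\infty$ while $\kappa=|G(\xi)|\to0$. This contradicts $\Phi=0$.

If $\xi_*\le0$, then $f(s_1)\to0$. When $\chi=1$ we also have $\kappa\ge|1-\xi|^L/C$, so $\liminf\kappa^{1/L}\ge1$. The bound $\kappa\le(1-\xi_0)^L/\xi_0$ then forces $\xi_0\to0$. Thus $\Phi\le-f(|p|)+o(1)$, which is again a contradiction.

**(ii) The leading term.** The left side of (5.1) is at most $CL\operatorname{Im}\xi$. The right side is at least $\operatorname{Im}\xi/|\xi-p^2|$, and likewise with $r$. Therefore
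$$|\xi-p^2|,\ |\xi-r^2|\ge1/(CL).\tag{5.2}$$
It follows that $\kappa^{1/L}\to1-\xi_*$, so $I_0$ and $I_1$ are exponentially small. Put $s_*=\sqrt{\xi_*}$. Equation (4.1) shows that $s_0\to\min(s_*,|p|,|r|)$, and that the convergence is exponentially fast if $s_*>\min(|p|,|r|)$.

Let $z=e^{2f(s_*)}$. If $r\le0$, the limit of $\Phi=0$ is $z^2=ab$. If $r>0$, it is $z^2\min(z,a,1/b)=a$. In both cases the unique solution is $z=z_*$, so the whole sequence converges. With $\hat r=(1-\hat b)/(1+\hat b)$, formula (4.3) gives $2\Delta_L\to2s_*+p+\hat r$. This is (1.1).

**(iii) The correction.** Write $\operatorname{artanh}s_1=t+i\varepsilon$ and $t_*=f(s_*)$. Since $1-\xi=\cosh^{-2}(t+i\varepsilon)$,
$$|\arg(1-\xi)|\sim2s_*\varepsilon,\qquad\operatorname{Re}s_1=\tanh t+s_*(1-s_*^2)\varepsilon^2(1+o(1)).$$

Suppose $b>a^{-1/3}$. If $\chi=1$, then $s_*>r$, so $s_0-r$ is exponentially small. In all cases $\Phi=0$ shows that $t-t_*$ is exponentially small.

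If $a>b$, then $r^2<\xi_*<p^2$, and the right side of (5.1) tends to $\pi$. If $a=b$, then $\xi_*=p^2=r^2$. By (5.2) we have $\xi-p^2\sim2is_*(1-s_*^2)\varepsilon$, so the right side again tends to $\pi$.

Suppose $b<a^{-1/3}$. Then $\chi=1$ and $\xi_*<\min(p^2,r^2)$, so the right side of (5.1) tends to $2\pi$. Put $t_0=f(s_0)$. Near $t_*$, the function $\log G(\tanh^2t)$ is analytic and real on the real axis. Its derivative there is at most $-L/C$, and its second derivative is $O(L)$. The identity $|G(\xi)|=G(\xi_0)$ therefore gives $t-t_0=O(\varepsilon^2)$.

By $\Phi=0$, the quantity $2t+t_0-3t_*$ is exponentially small. Hence $2\tanh t+\tanh t_0=3s_*+o(\varepsilon^2)$.

In both cases $\varepsilon\sim k\pi/(2s_*L)$, and (4.3) gives $\Delta_L-\Delta_\infty\sim s_*(1-s_*^2)\varepsilon^2$. Since $(1-s_*^2)/(4s_*)=1/(z_*-z_*^{-1})$, this is (1.2). ∎

### 5.2. Maximal current phase and crossovers

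Fix $P,R\in(-\infty,\infty]$. Put $e_P(X)=P^2-X$ for finite $P$, and $e_\infty=1$. With the convention $|\arg(X-\infty)|=\pi$, define
$$\mathcal G(X)=\frac{e^{-X}e_P(X)e_R(X)}X,\qquad\vartheta(X)=|\operatorname{Im}X|+|\arg X|-|\arg(X-P^2)|-|\arg(X-R^2)|.$$
For $\tau>0$, the equation $e^{-X}e_Pe_R=\tau X$ has exactly one real root $X_0\le\min(P^2,R^2)$, which is simple and nonnegative. We show below that exactly two further roots $X_{\pm1}$ have $\vartheta=0$.

Put $\zeta_j=\sqrt{X_j}$. Let $\chi=1$ if $P$ and $R$ have strictly opposite signs, and $\chi=0$ otherwise. Define
$$J_k=\frac1{4\pi}\int_{\mathbb R}v^k\log\Big(1-\frac\tau{\mathcal G(-v^2)}\Big)\mathrm dv,$$
$$\mathfrak m_1=\zeta_1+\zeta_{-1}+\chi\zeta_0-P_--R_--J_0,\qquad \mathfrak m_3=\tfrac13\big(\zeta_1^3+\zeta_{-1}^3+\chi\zeta_0^3-P_-^3-R_-^3\big)+J_2.$$

**Theorem 5.2.** The function $\mathfrak m_1(\tau)$ has a unique zero $\tau_*$. If the TASEP rates satisfy $\sqrt L\,p\to P$ and $\sqrt L\,r\to R$, then
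$$L^{3/2}\Delta_L\to g(P,R):=-\tfrac12\mathfrak m_3(\tau_*).$$
For $P,R\in\{0,\infty\}$ one has $g(P,R)>0$.

The last statement covers all fixed rates $\alpha,\beta\in[1/2,1]$. The constant of Section 1.6 is $g=g(\infty,\infty)$.

*Proof.* **(i) Convergence at fixed $\tau$.** Put $n_P=1/L$ if $P$ is finite, and $n_P=p^2$ otherwise. Define $n_R$ likewise. Take $\kappa=Ln_Pn_R\tau_L$ with $\tau_L\to\tau$. In the variable $X=L\xi$, equation (4.1) converges locally uniformly to $e^{-X}e_Pe_R=\tau X$, and $\Theta\to\vartheta$.

We claim that $X=L\xi_{\pm1}$ stays bounded. The bound $|\arg(1-\xi)|\le2\pi/L$ gives $\operatorname{Re}\xi<1$ and $|\operatorname{Im}X|\le C(1+|\operatorname{Re}X|/L)$. If $\operatorname{Re}X\to+\infty$, then
$$\tau_L\le C|X|e^{-\operatorname{Re}X}\to0.$$
If $\operatorname{Re}X\to-\infty$, then
$$\tau_L\ge\frac{(1+|\operatorname{Re}X|/L)^L}{C|X|}\to\infty.$$
Both are impossible. Hurwitz's theorem and Lemma 4.1 now show that there are exactly two roots $X_{\pm1}$, and that $\sqrt L\,s_j\to\zeta_j$ for $j=0,\pm1$.

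For $L\ge4$ we have
$$w(v/\sqrt L)\le\log\big(1+C(v^2+v^{-2})(1+v^2/4)^{-4}\big).$$
Dominated convergence gives
$$\sqrt L\,I_0\to J_0,\qquad L^{3/2}(I_1-I_0)\to J_2,\qquad\sqrt L\,\Phi\to\mathfrak m_1(\tau).\tag{5.3}$$

**(ii) The zero of $\mathfrak m_1$.** As in Lemma 4.1, $X_{\pm1}$ are real exactly for $\tau\le\tau_0$. Here $\tau_0>0$ if $P$ and $R$ are both finite, and $\tau_0=0$ otherwise.

The computation in part (ii) of the proof of Theorem 4.3 applies unchanged and gives $\mathfrak m_1>0$ on $(0,\tau_0]$. By part (iii) of that proof and passage to the limit, $\mathfrak m_1+J_0$ is nonincreasing on $(\tau_0,\infty)$. So $\mathfrak m_1$ decreases strictly there and tends to $-\infty$.

If $\tau_0=0$, let $\tau\to0$. The roots $X_{\pm1}$ satisfy $|\operatorname{Im}X|\le2\pi$. They cannot approach a zero of $\mathcal G$, since $\vartheta<0$ near such a zero. Hence $\operatorname{Re}X_{\pm1}\to+\infty$ and $\mathfrak m_1\to+\infty$.

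In all cases $\mathfrak m_1$ has a unique zero $\tau_*$, and changes sign there.

**(iii) The gap.** By (5.3) and the sign statement in Theorem 4.3, the zero of $\Phi$ satisfies $\tau_L\to\tau_*$. Subtract $\Phi=0$ from (4.3), and use $\operatorname{Re}s-f(s)=-\frac13\operatorname{Re}s^3+O(|s|^5)$. With (5.3) this gives $2L^{3/2}\Delta_L\to-\mathfrak m_3(\tau_*)$.

**(iv) Positivity.** In the cases $(\infty,\infty)$, $(0,\infty)$ and $(0,0)$, we have $\mathcal G=\pm X^\nu e^{-X}$ with $\nu=-1,0,1$ respectively. The logarithm in $J_k$ is $\log(1+\tau v^{-2\nu}e^{-v^2})$.

Let a dot denote $\tau\partial_\tau$. Differentiating $\mathcal G(\zeta^2)=\tau$ gives $(\zeta^2-\nu)\dot\zeta=-\zeta/2$. Integration by parts gives $\dot J_2+\nu\dot J_0=J_0/2$. Hence
$$\dot{\mathfrak m}_3-\nu\dot{\mathfrak m}_1=-\mathfrak m_1/2.$$
So $\mathfrak m_3-\nu\mathfrak m_1$ attains its minimum over $(\tau_0,\infty)$ at $\tau_*$, where it equals $-2g(P,R)$.

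It suffices to find one negative value. Take $y=(2-\nu)\pi/2$ and $\tau=y^\nu$, so that $X_{\pm1}=\pm iy$. Then
$$\mathfrak m_3-\nu\mathfrak m_1=-\sqrt{2y}\,(y/3+\nu)+J_2+\nu J_0.$$
In all three cases the first term is below $-1.7$, and $J_2\le\frac\tau{4\pi}\int v^{2-2\nu}e^{-v^2}\mathrm dv<0.23$. For $\nu=1$ we have $J_0\le\frac1{4\pi}\int\log(1+\tau/v^2)\,\mathrm dv=\sqrt\tau/2<0.63$. The total is negative. ∎

## 6. Partial asymmetry

In this section $0<q<1$ and $a,b<1$. We replace (3.2) by a $q$-Wronskian identity, and then continue the solution from the TASEP.

### 6.1. A Wronskian identity

With $(z;q)_\infty=\prod_{k\ge0}(1-zq^k)$, put
$$F(z)=\big(2+z+z^{-1}\big)^L\,\frac{(z^2;q)_\infty(z^{-2};q)_\infty}{\prod_e(ez;q)_\infty(e/z;q)_\infty}.$$
Direct cancellation gives $\rho(z)=F(z)/F(qz)$.

**Proposition 6.1.** There is a unique function $\mathcal Q$, meromorphic on $\mathbb C$, with $\mathcal Q(0)=1$ and
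$$\mathcal Q(z)+\rho(z)\mathcal Q(q^2z)=\Lambda(z)\mathcal Q(qz).\tag{6.1}$$
It is real on the real axis and analytic near the closed unit disc. For some real constant $\kappa$,
$$\mathcal Q(z)\mathcal Q(1/z)-\mathcal Q(qz)\mathcal Q(q/z)=\kappa F(z).\tag{6.2}$$

*Proof.* By Proposition 3.3(2), $\Lambda(0)=1+\rho(0)$, where $0\le\rho(0)<1$. Comparing coefficients of $z^k$ in (6.1) gives a recursion for the Taylor coefficients of $\mathcal Q$. Its leading factor is $(1-q^k)(1-\rho(0)q^k)$, which is bounded below for $k\ge1$. So the coefficients are determined and grow at most geometrically. Equation (6.1) continues the series to $\mathbb C$.

After multiplication by $\prod_e(1-ez)$, both $\Lambda$ and $\rho$ are analytic for $|z|<1/q$. By (6.1) the same holds for $\mathcal Q$.

Let $\mathcal W$ be the left side of (6.2). Write (6.1) at $z$ and at $1/(qz)$, and eliminate $\Lambda$ with the crossing relation. The result is $\mathcal W(z)=\rho(z)\mathcal W(qz)$. Hence $\mathcal W/F$ is invariant under $z\mapsto qz$ and $z\mapsto1/z$. It suffices to show that it has no pole in the annulus $1\le|z|\le q^{-1/2}$.

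After multiplication by $\prod_e(1-ez)$, both $\mathcal W$ and $F$ are analytic in this annulus. The zeros of the second product are $-1$, $1$ and $\pm q^{-1/2}$, of orders $2L+2$, $2$ and $1$. Each of these points is fixed by $z\mapsto1/z$ or $z\mapsto1/(qz)$, so $\mathcal W/F$ has even order there. We need only show that any pole is at most simple.

At $\pm q^{-1/2}$ this is clear. At $z=1$ we have $\rho=0$ and $\Lambda=1$, so $\mathcal W(1)=0$. Near $z=-1$, equation (6.1) and Proposition 3.3(3) give
$$\mathcal W=\big(\Lambda(z)\Lambda(1/z)-1\big)\mathcal Q(qz)\mathcal Q(q/z)+O\big((1+z)^{2L+1}\big)=O\big((1+z)^{2L+1}\big).$$
Thus $\mathcal W/F$ is analytic and bounded on $\mathbb C^*$, and hence constant. ∎

### 6.2. Continuation from the totally asymmetric case

**Theorem 6.2.** For $0<q<1$ and $a,b<1$, one has $L^{3/2}\Delta_L\to(1-q)\,g(\infty,\infty)$.

*Proof.* For $\theta\in[0,1]$, replace $(q,c,d)$ by $(\theta q,\theta c,\theta d)$, keeping $a,b$ fixed. The matrix $\widetilde K$ has a limit at $\theta=0$. Its lower left entry then multiplies $U^{01}=0$, so $\theta=0$ gives the TASEP operator.

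For fixed $L$, the functions $\Lambda$ and $\mathcal Q$ are continuous in $\theta$ near the closed unit disc. At $\theta=0$ we have $\rho=0$ and $\mathcal Q=\Lambda$.

Put $Y(z)=\mathcal Q(z)/\mathcal Q(\theta qz)$. In terms of $s=(1-z)/(1+z)$, identity (6.2) becomes
$$Y(z)Y(1/z)=1-\frac{\tau Ls^2}{(1-s^2)^L}\cdot\frac{h(z)}{\mathcal Q(\theta qz)\,\mathcal Q(\theta q/z)}.\tag{6.3}$$
Here $h$ is independent of $L$, continuous in $\theta$, analytic near the unit circle and nonnegative on it, with $h(1)=1$. The real number $\tau$ is continuous in $\theta$. At $\theta=0$ it is the $\tau_L$ of Theorem 5.2, with $P=R=\infty$.

Fix $\varrho\in(q,1)$ and write $\zeta_\pm^*=\zeta_{\pm1}(\tau_*)$. Choose $\varepsilon<\min(1/2,\tau_*)$ small enough that:

- the closed $\varepsilon$-discs about $\zeta^*_\pm$ are disjoint and lie in the open right half-plane;
- for $|\tau-\tau_*|\le\varepsilon$, these discs contain no solution of $\mathcal G(\zeta^2)=\tau$ other than $\zeta_{\pm1}(\tau)$.

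Call $\theta$ *$\varepsilon$-good* if the following hold.

(a) $|\tau-\tau_*|\le\varepsilon$.

(b) $|\mathcal Q-1|\le\varepsilon$ on $|z|\le\varrho$.

(c) $\mathcal Q$ has exactly two zeros in the closed unit disc, and their coordinates $s_\pm$ satisfy $|\sqrt L\,s_\pm-\zeta_\pm^*|\le\varepsilon$.

**(i) The bounds improve.** Take any sequence of $\varepsilon$-good values $\theta$ with $L\to\infty$. By (a), (b) and (6.3), the function $w(v)=\log|Y|^2$ on the line $s=iv$ satisfies
$$0\le w(v)\le CLv^2(1+v^2)^{-L}.$$
By (b) and (c), $Y$ is analytic near the closed disc and its only zeros there are $s_\pm$. Formula (A.1) gives $|\log Y|\le CL^{-1/2}$ for $|z|\le\varrho$. Since $Y(0)=1$, the Schwarz lemma improves this to $CL^{-1/2}|z|$. Now $\mathcal Q(z)=\prod_{k\ge0}Y((\theta q)^kz)$, so $\mathcal Q\to1$ uniformly on $|z|\le\varrho$.

The last factor of (6.3) therefore tends to $1$ when $s=O(L^{-1/2})$. Pass to a subsequence along which $\tau$ and $\sqrt L\,s_\pm$ converge. Evaluating (6.3) at the zeros of $Y$ shows that the limits of $\sqrt L\,s_\pm$ solve $\mathcal G(\zeta^2)=\tau$. So they are $\zeta_{\pm1}(\tau)$.

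By (6.1), $Y-\Lambda$ vanishes to order at least $2L+1$ at $z=-1$. Hence $Y$ has the expansion (3.1), with $\theta q$ in place of $q$. Lemma A.1 gives
$$f(s_+)+f(s_-)=I_0,\qquad\frac{2\Delta_L}{1-\theta q}=s_++s_--I_1,$$
with $I_0,I_1$ formed from the present $w$.

By dominated convergence, the first equation becomes $\mathfrak m_1(\tau)=0$, so $\tau=\tau_*$. Subtracting it from the second, as in Theorem 5.2, gives
$$\frac{L^{3/2}\Delta_L}{1-\theta q}\to g(\infty,\infty).\tag{6.4}$$
These limits do not depend on the subsequence. In particular, for all large $L$, every $\varepsilon$-good $\theta$ is $\varepsilon/2$-good.

**(ii) Every $\theta$ is good.** For large $L$, the value $\theta=0$ is $\varepsilon$-good. Conditions (a) and (c) follow from Proposition 4.2 and Theorem 5.2. Condition (b) follows from the estimate in (i), since the denominators in (6.3) equal $1$ at $\theta=0$.

Under (a) and (b), identity (6.3) gives $|Y|\ge1$ on the unit circle. So no zero of $\mathcal Q$ can lie on that circle, and by Hurwitz's theorem the set of $\varepsilon$-good $\theta$ is closed. By (i) it is also open. It therefore contains $\theta=1$, and (6.4) proves the theorem. ∎

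## Appendix A. A Poisson formula

**Lemma A.1.** Let $Y(s)$ be meromorphic near the closed half-plane $\operatorname{Re}s\ge0$, including $\infty$. Suppose it is real on the real axis and that $Y(\infty)=1$. Let $s_j$ and $t_j$ be its zeros and poles in $\operatorname{Re}s>0$, all different from $1$. Put $w(v)=\log|Y(iv)|^2$, and define $f,I_0,I_1$ as in Section 4.3. Then, for $\operatorname{Re}s>0$,
$$Y(s)=\prod_j\frac{s-s_j}{s+s_j}\prod_j\frac{s+t_j}{s-t_j}\;\exp\Big(\frac1{2\pi}\int_{\mathbb R}\frac{s\,w(v)}{s^2+v^2}\,\mathrm dv\Big).\tag{A.1}$$
Consequently,
$$\log|Y(1)|=-2\Big(\sum_jf(s_j)-\sum_jf(t_j)-I_0\Big),$$
$$Y(s)=1-\frac2s\Big(\sum_js_j-\sum_jt_j-I_1\Big)+O(s^{-2}),\qquad s\to\infty.$$

*Proof.* The zeros and poles are closed under conjugation, so the two products have modulus $1$ on the imaginary axis. Dividing $Y$ by them leaves a function with no zeros or poles in the open half-plane, equal to $1$ at $\infty$. Its logarithm has at worst logarithmic singularities on the boundary. It is therefore the Schwarz integral of the even function $w/2$, which is (A.1). The consequences follow by setting $s=1$, and by letting $s\to\infty$ with $w(v)=O(v^{-2})$. ∎
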